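\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{a4wide}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{proposition}{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\real}{\mathbb{R}}
\newcommand{\integer}{\mathbb{Z}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calI}{\mathcal{I}}
\newcommand{\calK}{\mathcal{K}}

\title[Topology of small sub-Riemannian balls]{Topology of small balls in sub-Riemannian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We answer in the negative the question whether sufficiently small sub-Riemannian balls are homeomorphic to Euclidean balls. We construct a smooth bracket generating structure of rank two on $\real^4$ such that, for every sufficiently small $r$, the ball of radius $r$ about the origin has first Betti number at least $2^{1/r}$. None of the corresponding spheres is a topological sphere. Such examples exist in every rank and corank greater than one, whereas in corank one we prove that small balls are always standard. We also give an equiregular example, whose tangent cone is the same Carnot group at all points. The main tool is a quantitative form of the second-order obstruction that makes the Martinet curve semi-rigid.
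\end{abstract}

\maketitle

\section{Introduction}

The purpose of this paper is to decide whether small balls of a sub-Riemannian manifold have the topology of Euclidean balls. We consider a connected manifold $M$ of dimension $n$ with a bracket generating sub-bundle $\calH\subset TM$ of rank $k$ and a metric $\mathbf h$ on $\calH$, all of class $C^\infty$. The number $n-k$ is the corank. The Carnot-Carath\'eodory distance $d_{C-C}$ is the infimum of lengths of curves tangent to $\calH$. We write $B(p,r)$, $\overline B(p,r)$ and $\Sigma(p,r)$ for the sets where the distance from $p$ is less than $r$, at most $r$, and equal to $r$.

Much is known about the approximate shape of these sets; see \cite{ABB,Bel,Gromov,Mon}. The distance induces the manifold topology. A small ball can be contracted inside a concentric ball of comparable radius, and after rescaling it converges to a ball of the nilpotent approximation, which is a topological ball. These facts do not determine the topology of $B(p,r)$ itself. Whether it is a topological ball for small $r$ is one of the open problems collected by Montgomery in \cite[Chapter~10]{Mon}. Affirmative answers under additional assumptions on the distribution were given by Baryshnikov \cite{Bar}. Two other problems of that chapter, the smoothness of minimizers and the Sard property of the endpoint map, have recently received negative answers \cite{CJM,LRT,WZ}. To our knowledge, no counterexample was known for small balls.

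We show that the answer is affirmative for all structures of corank one, and negative for every pair $(k,n)$ with $2\leq k\leq n-2$. In our examples the failure occurs at \emph{every} small radius: the open and the closed ball of radius $r$ about a fixed point have at least $2^{1/r}$ independent one-dimensional homology classes. Equiregularity does not prevent this.

The starting point is the notion of a semi-rigid curve, introduced by Grong, Markina and Vasil'ev \cite[Section~3.3]{GMV}. Along such a curve, some solutions of the linearized horizontality condition do not come from horizontal variations with fixed endpoints. In their model example the obstruction is the integral of a square. This example goes back to Montgomery \cite{Mon94} and to Bryant and Hsu \cite{BH}, and our quantitative version of it is close to the estimates of Liu and Sussmann \cite{LS}. We use the obstruction to split the outer layer of a ball into branches, which are then made to touch. Two further devices have precedents. Producing many critical values by a sequence of binary choices is Kupka's idea \cite{Kupka}, brought to sub-Riemannian geometry by Lerario, Rizzi and Tiberio \cite{LRT}. A moment problem was used by Wang and Zelenko \cite{WZ} to obtain an equiregular counterexample to the Sard conjecture.

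The paper is arranged as follows. Section~2 explains the mechanism. Section~3 treats corank one (Theorem~\ref{th:corankone}). The examples are defined in Section~4. In Section~5 we study their almost straight horizontal curves and find sets of codimension two that a ball cannot meet. In Section~6 we construct loops in the ball that link these sets, and deduce the main result (Theorem~\ref{th:main}) and its corollaries.

\section{Motivation}

We begin with conventions. A ball is called \emph{standard} if some homeomorphism of the closed Euclidean unit ball onto $\overline B(p,r)$ takes the interior onto $B(p,r)$. We use the following basic facts, for which we refer to \cite{ABB,Mon}. The sets $B(p,r)$ are open in $M$. The sets $\overline B(p,r)$ are compact for small $r$, and each of their points is then joined to $p$ by a minimizing curve. In an orthonormal frame of $\calH$ near $p$, the endpoint map is smooth on a neighborhood of zero in $L^2([0,1],\real^k)$.

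The next two subsections are explanatory, and the proofs do not depend on them.

\subsection{Dilations}\label{sec:dilations}

Suppose that $M=\real^n$ carries diagonal dilations with positive weights that multiply the distance by a constant, as a Carnot group does. Every nonzero orbit meets $\Sigma(0,r)$ exactly once, so all balls about the origin are standard. For a general structure such a symmetry holds only up to an error $o(r)$ in the distance. Any nontrivial topology must therefore come from a layer of thickness $o(r)$ along the sphere.

\subsection{Semi-rigid curves and handles}

Consider the Martinet constraint $dw=y^2\,dx$ and the curve $(x,y,w)=(t,0,0)$, $0\le t\le1$. A horizontal variation with $y=sv(t)+o(s)$ and fixed initial point satisfies
$$w(1)=s^2\int_0^1v^2\,dt+o(s^2).$$
Thus it cannot fix the final point unless $v=0$, although the linearized constraint gives no such restriction. More generally, impose $dw=q(x,y)^2\,dx$. A planar curve that moves almost entirely forward, and whose lift ends with small $w$, has to stay near the set $q=0$. We think of this set as a system of rails.

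Take two rails $y=\pm a$, and a second vertical coordinate $Z$ that equals $\kappa\pm(r_\kappa-x)$ along them. The two branches of the ball that follow the rails arrive at the level $Z=\kappa$ from opposite sides. When the radius exceeds $r_\kappa$ by about $a$, they touch and form a handle.

Smoothness of the structure will force $a$ to be smaller than every power of the radius, and we can detect one handle only in an interval of radii of length comparable to $a$. For this reason the rails first pass through $N$ consecutive forks. They produce $2^N$ values of $\kappa$, with radii $r_\kappa$ much closer to each other than $a$.

\section{Distributions of corank one}

The following result shows that our examples have the least possible dimension and corank. Its special cases overlap with \cite{Bar}. The proof uses the convexity of the image of a small ball under a local diffeomorphism, as in Polyak's convexity principle \cite{Polyak}.

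\begin{theorem}\label{th:corankone}
Let $(M,\calH,\mathbf h)$ have corank one, and let $p\in M$. Then all sufficiently small balls centered at $p$ are standard.
\end{theorem}

\begin{proof}
Choose an orthonormal frame of $\calH$, and coordinates $(x,z)\in\real^k\times\real$ centered at $p$ in which the frame at $p$ is $\partial_{x_1},\dots,\partial_{x_k}$. Let $E=(E_1,E_2)$ be the endpoint map. Then $dE_1(0)u=\bar u$, the mean value of the control $u$. Let $L^2_0$ be the space of controls of mean zero. The differential at zero of
$$\Phi(u)=(E_1(u),u-\bar u)\in\real^k\times L_0^2$$
is a surjective linear isometry. Hence $\Phi$ is a local diffeomorphism, and the Hessian of $\|\Phi^{-1}\|^2$ at zero is twice the inner product. In particular, this function is strictly convex near zero.

For small $r$, the sets $C=\Phi(\{\|u\|\le r\})$ and $C^\circ=\Phi(\{\|u\|<r\})$ are therefore convex. The set $C^\circ$ is open, and it contains the open segment between any two distinct points of $C$. The closed and the open ball are the images of $C$ and $C^\circ$ under a continuous map of the form $(x,v)\mapsto(x,\zeta(x,v))$.

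Let $P\subset\real^k$ be the projection of $C$. It is convex, and it is compact because it is also the projection of $\overline B(p,r)$. The projection of $C^\circ$ is open, convex and dense in $P$, so it is the interior of $P$. The slices of $C$ are convex, and consequently
$$\overline B(p,r)=\{(x,z)\colon x\in P,\ z_-(x)\le z\le z_+(x)\}.$$
By compactness, $z_+$ is upper and $z_-$ is lower semicontinuous.

Over $x\in\partial P$ the slice of $C$ misses $C^\circ$, so it is one point. Hence $z_-=z_+$ on $\partial P$, and both functions are continuous at the points of $\partial P$. Over an interior point $x$, the slice of $C^\circ$ is nonempty and dense in the slice of $C$. The fiber of the open set $B(p,r)$ over $x$ is thus a nonempty open interval, dense in $[z_-(x),z_+(x)]$. It follows that $z_-(x)<z_+(x)$ and that this fiber is $(z_-(x),z_+(x))$. Openness of $B(p,r)$ now gives the remaining semicontinuity of $z_\pm$ at $x$.

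Finally, map the unit disk of $\real^k$ homeomorphically onto $P$, and map the vertical chords of the Euclidean unit ball affinely onto the corresponding segments $[z_-,z_+]$. This is the required homeomorphism.
\end{proof}

\section{Construction of the sub-Riemannian structures}

Our distributions are Ehresmann connections over the Euclidean plane. Their coefficients are sums of terms supported at different scales.

\subsection{Fixed data}

Fix a smooth nondecreasing function $\chi$ with $\chi=0$ on $(-\infty,0]$ and $\chi=1$ on $[1,\infty)$. Put
$$S(t)=\int_0^t(1-s^2)^{12}\,ds\Big/\int_0^1(1-s^2)^{12}\,ds .$$
This is an odd increasing polynomial, and $S(t)=\pm1+O(|t\mp1|^{13})$ near $\pm1$. Hence there is a positive integer $C_0$ such that
\begin{equation}\label{eq:S}
|S(t)|\le\exp\big(\tfrac14C_0(t^2-1)^2\big),\qquad t\in\real.
\end{equation}
Set
$$T=2^{27},\qquad K=(2^{12}T)^4,\qquad \Psi(t)=\big(1-t^2/K^2\big)^{(C_0+100)K^2}.$$
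Then $\Psi$ is a polynomial, $\Psi(0)=1$, and
\begin{equation}\label{eq:Psi}
0\le\Psi(t)\le e^{-(C_0+100)t^2}\qquad\text{for }|t|\le K.
\end{equation}

\subsection{One scale}

For a large integer $j$, let
$$\rho=4^{-j},\quad a=2^{-1/\rho},\quad b=\rho^2a^{1/2},\quad c=a^{3/4},\quad N=2/\rho,\quad\delta=\rho^6 .$$
We attach the index $j$ only when several scales occur together. The symbols $O$ and $o$ refer to $j\to\infty$. They are uniform in all points, curves, radii and indices that occur at scale $j$, and all statements are made for sufficiently large $j$. Notice that $a=o(c)$, $c=o(b)$, $2^N=a^{-2}$, and that $a$ is smaller than every power of $\rho$.

For $0\le i\le N$, put $\xi_i=\rho+(8i+4)\delta$ and $t_i=(x-\xi_i)/\delta$. Define functions of $x$ by
$$\mu_i=\chi(3-|t_i|)\quad(i<N),\qquad\mu_N=\chi(3+t_N),\qquad\nu_i=\chi(t_i)\quad(i\le N).$$
The functions $\mu_0,\dots,\mu_N$ have disjoint supports. The derivatives of all $\mu_i$ and $\nu_i$ are supported in the interior of
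$$J=[\rho,\ \rho+8(N+1)\delta],$$
an interval of length $O(\rho^5)$. Let
$$h(x)=b\,(a/b)^{\chi(2x/\rho-3)}.$$
Then $a\le h\le b$ and $h'=O(\rho^{-2})h$. Moreover, $h=b$ for $x\le3\rho/2$, in particular on $J$, and $h=a$ for $x\ge2\rho$.

We now introduce three functions of $(x,y)$:
\begin{equation}\label{eq:q}
u=\frac{y^2-h^2}{2h},\qquad q=\mu_N\,\frac ua+\sum_{i<N}\mu_i\,\frac{u^2-c^2}{2ca},
\end{equation}
\begin{equation}\label{eq:f}
f=S\Big(\frac yh\Big)\big(1-\nu_N-\Psi(q)\big)+\sum_{i<N}2^i\nu_i'\,S\Big(\frac uc\Big)\Big(1+\frac{a^2}2S\Big(\frac yh\Big)\Big).
\end{equation}
Both $q$ and $f$ vanish for $x\le\rho$. The rails are $u=\pm c$ where $\mu_i>0$, $i<N$, and $y=\pm h(x)$ where $\mu_N>0$.

\begin{lemma}\label{lem:Lip}
In the strip $|y|\le a^{1/2}$, the function $(1+|q|)^{1/4}$ is Lipschitz with constant $1/a$.
\end{lemma}

\begin{proof}
It is enough to show that $a|\nabla q|\le4(1+|q|)^{3/4}$. In the strip we have
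$$\partial_yu=\frac yh,\qquad\Big(\frac yh\Big)^2=1+\frac{2u}h,\qquad\partial_xu=-\frac{h'}h(u+h),\qquad|u|\le\frac ah .$$

On the support of $\mu_N$ we obtain $a^2|\partial_yq|^2=\mu_N^2(1+2u/h)\le1+2|q|$. If $x\in J$, then $\partial_xq=\mu_N'u/a=O(1/(\delta b))=o(1/a)$. To the right of $J$ we use $|q|\le1/a$ to get
$$|\partial_xq|=O(\rho^{-2})(|q|+b/a)=O(\rho^{-2}a^{-1/2})(1+|q|)^{3/4}.$$

On the support of $\mu_i$, $i<N$, write $q=\mu_iQ$ with $Q=(u^2-c^2)/(2ca)$. Then
$$(u/c)^2\le1+2|Q|,\qquad(y/b)^2\le1+|u|/c\le2(1+2|Q|)^{1/2}.$$
Therefore
$$a|\partial_yq|=\mu_i\,|u/c|\,|y/b|\le\sqrt2\,\mu_i(1+2|Q|)^{3/4}\le\sqrt2\,(1+2|q|)^{3/4}.$$
Also $Q=O(\rho^{-4}/c)$, so $\partial_xq=\mu_i'Q=o(1/a)$.

In all cases $a|\partial_yq|\le3(1+|q|)^{3/4}$ and $a|\partial_xq|=o(1)(1+|q|)^{3/4}$.
\end{proof}

\subsection{Summation over the scales}\label{sec:sum}

Put
$$F_j=\chi(14-x/\rho)\,f,\qquad G_j=\chi(14-x/\rho)\,q^2.$$
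These functions are supported in $\rho\le x\le14\rho$. Near any $x$, at most one index $i$ contributes to \eqref{eq:q} and \eqref{eq:f}. Thus $F_j$ and $G_j$ are locally given by finitely many polynomial expressions, independent of $j$, in $y$ and in
$$h^{\pm1},\quad a^{\pm1},\quad c^{\pm1},\quad 2^i,\quad\mu_i,\quad\nu_N,\quad\nu_i',\quad\chi(14-x/\rho).$$
For every $l\ge0$, the $l$-th derivative of each of the listed functions is $O(\rho^{-6l}a^{-2})$. Hence there is an integer $D\ge1$, independent of $j$ and $l$, such that $F_j$ and $G_j$ are polynomials in $y$ of degree at most $D$, and the $l$-th derivatives of their coefficients are $O(\rho^{-6l}a^{-D})$.

Let $m=4D+5$, choose a large $j_0$, and define
\begin{equation}\label{eq:FG}
\begin{aligned}
F(x,y)&=y^m+\sum_{j\ge j_0}a_j^{2D}F_j\big((-1)^jx,y\big),\\
G(x,y)&=xy^{m-1}+\sum_{j\ge j_0}a_j^{2D}G_j\big((-1)^jx,y\big).
\end{aligned}
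\end{equation}
The series converge locally uniformly with all derivatives. Their sums are smooth and vanish to infinite order on $x=0$.

Let $\calI$ be any finite set of pairs of integers $(\alpha,\beta)$ with $\alpha\ge0$ and $\beta\ge1$, containing neither $(0,m)$ nor $(1,m-1)$. Denote by $\calI^+$ the union of $\calI$ with these two pairs. On $M_\calI=\real^{4+|\calI|}$, with coordinates $x,y,z,w,(v_{\alpha\beta})_{(\alpha,\beta)\in\calI}$, consider
$$X=\partial_x+A,\qquad Y=\partial_y,\qquad A=F\,\partial_z+G\,\partial_w+\sum_{(\alpha,\beta)\in\calI}x^\alpha y^\beta\,\partial_{v_{\alpha\beta}}.$$
We let $(\calH,\mathbf h)$ be the structure with orthonormal frame $X,Y$. The basic example is $M_\emptyset=\real^4$.

\begin{lemma}\label{lem:bracket}
The distribution $\calH$ is bracket generating.
\end{lemma}

\begin{proof}
The fields $V_{\alpha\beta}=\partial_x^\alpha\partial_y^\beta A$, where $\alpha\ge0$ and $\beta\ge1$, commute with each other and satisfy
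\begin{equation}\label{eq:brackets}
[Y,X]=V_{01},\qquad[X,V_{\alpha\beta}]=V_{\alpha+1,\beta},\qquad[Y,V_{\alpha\beta}]=V_{\alpha,\beta+1}.
\end{equation}
Suppose that they do not span the vertical space over some point. Then, for a nontrivial combination $P=\lambda F+\lambda'G+\sum\lambda_{\alpha\beta}x^\alpha y^\beta$, the function $\partial_yP$ vanishes there to infinite order. Since $P$ is a polynomial in $y$, its coefficient of $y^\beta$ vanishes to infinite order at the corresponding $x$ for each $\beta\ge1$. For $\beta\ge m-1$ these coefficients are polynomials in $x$, so $\lambda=\lambda'=0$. Then $P$ is a polynomial and all $\lambda_{\alpha\beta}$ vanish, which is a contradiction.
\end{proof}

\section{Almost straight horizontal curves}

A horizontal curve starting at the origin is the lift of a planar curve $\gamma$. Its length is the Euclidean length of $\gamma$, and its endpoint has $z=\int_\gamma F\,dx$ and $w=\int_\gamma G\,dx$.

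The intervals $[3\rho_j,12\rho_j]$ cover all small positive numbers. From now on we fix a large $j$ and a radius
$$3\rho\le r\le12\rho .$$
We assume that $j$ is even. For odd $j$ one replaces $(x,z,w)$ by $(-x,-z,-w)$. This exchanges the parities in \eqref{eq:FG}, and otherwise only changes the signs of some monomials, which play no role below.

Put $Z=a^{-2D}z$ and $W=a^{-2D}w$. In the rectangle
$$R=\{-\rho\le x\le13\rho,\ |y|\le a^{1/2}\},$$
the terms of \eqref{eq:FG} with index less than $j$ vanish. Those with index greater than $j$ add up to $O(a^{4D})$, because $a_{j+1}=a^4$. The two monomials are $O(a^{2D+2})$. Hence along any curve in $R$ that starts at the origin and has length at most one,
\begin{equation}\label{eq:ZW}
Z=\int f\,dx+o(a),\qquad W=\int q^2\,dx+o(a).
\end{equation}

\begin{definition}
A planar Lipschitz curve $\gamma(s)=(x(s),y(s))$, $0\le s\le\ell$, starting at the origin and parametrized by arc length, is called almost straight if $\ell\le r$ and the endpoint of its lift satisfies
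$$r-x\le Ta,\qquad|W|\le Ta .$$
\end{definition}

For such a curve $\int_0^\ell(1-\dot x)\,ds\le Ta$ and $\dot y^2\le2(1-\dot x)$. Consequently,
\begin{equation}\label{eq:straight}
s-Ta\le x(s)\le s,\qquad|y(s)-y(s')|^2\le2Ta\,|s-s'|.
\end{equation}
In particular, the curve lies in $R$.

\subsection{A rigidity estimate}

The next lemma is the form of semi-rigidity that we need. Backward motion is allowed in it.

\begin{lemma}\label{lem:rigid}
Along an almost straight curve, $|q|\le K$.
\end{lemma}

\begin{proof}
Let $H$ be the maximum of $|q|$ on the curve and let $L=(1+H)^{1/4}$. We may assume that $L\ge4$. Since $q=0$ at the origin, Lemma~\ref{lem:Lip} shows that a point of maximum is preceded by an arc of length $aL/2$ on which $(1+|q|)^{1/4}\ge L/2$. On this arc $|q|\ge L^4/16-1\ge H/32$. By \eqref{eq:ZW},
$$2^{-11}aLH^2\le\int q^2\,ds=\int q^2\,dx+\int q^2(1-\dot x)\,ds\le(T+1)a+TH^2a\le2TH^2a .$$
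Thus $L\le2^{12}T$, and $H\le K$.
\end{proof}

\subsection{A formula for the endpoint}

The sums $\kappa=\sum_{i<N}2^i\varepsilon_i$ with $\varepsilon_i=\pm1$ are exactly the odd integers with $|\kappa|<a^{-2}$. We call them \emph{labels}. Put
$$x_0=\int_0^\infty(1-\nu_N)\,dx\in[\rho,2\rho],\qquad r_\kappa=x_0+\tfrac12a^2\kappa .$$
For a sign $\sigma$, define a function on the plane by
$$\psi=1-\nu_N-\sigma S(y/h)\big(1-\nu_N-\Psi(q)\big).$$

\begin{lemma}\label{lem:label}
Every almost straight curve $\gamma$ determines a sign $\sigma$ and a label $\kappa$ with the following properties.
\begin{itemize}
\item[(a)] At all points of $\gamma$ with $x\in J$ we have $y/b=\sigma+o(1)$.
\item[(b)] The endpoint of the lift satisfies
$$\sigma(Z-\kappa)=r_\kappa-\int_\gamma\psi\,dx+o(a).$$
\item[(c)] Along $\gamma$ we have $|\psi|\le\frac12(1+e^{-q^2})$. In addition, $\psi\ge-\frac12$ where $x\le\max J$, while $\psi=\sigma S(y/h)\Psi(q)$ and $|\psi|\le e^{-100q^2}$ where $x\ge\max J$.
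\end{itemize}
\end{lemma}

\begin{proof}
{\bf (a)} For $i<N$, consider the time interval $I_i=[\xi_i,\xi_i+2\delta]$. By \eqref{eq:straight}, $\mu_i(x(s))=1$ for $s\in I_i$, and $\nu_i'(x(s))=0$ for $s\notin I_i$. On $I_i$, Lemma~\ref{lem:rigid} gives
\begin{equation}\label{eq:gate}
\Big(\frac uc\Big)^2=1+\frac{2aq}c=1+O(a^{1/4}),\qquad\Big(\frac yb\Big)^2=1+\frac{2u}b=1+O(\rho^{-2}a^{1/4}).
\end{equation}
So $u$ has a constant sign $\varepsilon_i$ on $I_i$, and we put $\kappa=\sum2^i\varepsilon_i$. All times at which $x(s)\in J$ lie in an interval of length $O(\rho^5)$. By \eqref{eq:straight}, the oscillation of $y$ on this interval is $O(\rho^{5/2}a^{1/2})=o(b)$. Together with \eqref{eq:gate}, this defines $\sigma$ and proves (a).

{\bf (b)} On $I_i$ we now have
$$S(u/c)=\varepsilon_i+O(a^{13/4}),\qquad S(y/h)=\sigma+O(\rho^{-26}a^{13/4}).$$
Moreover, $\int_\gamma\nu_i'\,dx=1$, $\int_\gamma|\nu_i'|\,ds=O(1)$, and $\sum_{i<N}2^i<a^{-2}$. Hence the sum over $i$ in \eqref{eq:f} contributes $\kappa(1+\frac12\sigma a^2)+o(a)$ to $\int_\gamma f\,dx$. The first term of \eqref{eq: f} equals $\sigma(1-\nu_N-\psi)$, and $\int_\gamma(1-\nu_N)\,dx=x_0$. Now (b) follows from \eqref{eq:ZW}.

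{\bf (c)} Write $\psi=(1-\nu_N)\psi_1+\nu_N\psi_2$, where
$$\psi_1=1-\sigma S(y/h)(1-\Psi(q)),\qquad\psi_2=\sigma S(y/h)\Psi(q).$$
Lemma~\ref{lem:rigid} allows us to use \eqref{eq:Psi}. For $x\le\rho$ we have $q=0$ and $\psi=1$. For $x\in J$, part (a) gives $\frac12\le\sigma S(y/h)\le\frac32$, whence $\psi_2\ge0$ and
$$-\tfrac12\le\psi_1\le\tfrac12(1+e^{-q^2}).$$
Wherever $\nu_N>0$ we have $q=u/a$, and so $|(y/h)^2-1|\le2|q|$. There \eqref{eq:S} and \eqref{eq:Psi} give $|\psi_2|\le e^{-100q^2}$. Since $\nu_N=1$ for $x\ge\max J$, all assertions follow.
\end{proof}

\subsection{Gaps between the branches}

Let $\calK$ be the set of labels satisfying
\begin{equation}\label{eq:K}
1.2\,a\le r-r_\kappa\le1.4\,a .
\end{equation}
The numbers $r_\kappa$ form an arithmetic progression with step $a^2$, which extends beyond both ends of $[2\rho,12\rho]$. Since $1/a\ge2^{3/r}$, we obtain
\begin{equation}\label{eq:count}
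|\calK|\ge\frac1{5a}-1\ge2^{1/r}.
\end{equation}
For $\kappa\in\calK$, define a continuous map $\Theta_\kappa\colon M_\calI\to\real^2$ by
$$\Theta_\kappa=\big(Z-\kappa,\ \max\{r-x,|W|\}-Ta\big).$$

\begin{proposition}\label{prop:gap}
For every $\kappa\in\calK$, the map $\Theta_\kappa$ has no zero in $\overline B(0,r)$.
\end{proposition}

\begin{proof}
Suppose that it has one. A minimizer from the origin to that point projects to an almost straight curve $\gamma$, whose lift ends with $Z=\kappa$. We show that this endpoint satisfies $r-x<Ta$ and $|W|<Ta$. This contradicts the vanishing of the second component of $\Theta_\kappa$.

By Lemma~\ref{lem:label}(b),(c), the label of $\gamma$ differs from $Z$ by at most $\frac12+O(\rho)$, so it equals $\kappa$. Introduce the nonnegative quantity
$$\Delta=\int_0^\ell(1-\psi\dot x)\,ds .$$
Lemma~\ref{lem:label}(b) and \eqref{eq:K} give
\begin{equation}\label{eq:defect}
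\Delta+(r-\ell)=r-r_\kappa+o(a)<1.5\,a .
\end{equation}

{\sc Step I.} We claim that $\psi\ge-\frac12$ along $\gamma$. At a point of $\gamma$ with $x\ge\max J$ and $|y|\le0.8\,h$, we have $|q|\ge0.18$. Therefore $|\psi|\le e^{-3.24}<\frac1{16}$ at such a point.

Assume that $\psi<-\frac12$ at a time $s_2$. By Lemma~\ref{lem:label}(c), we then have $x>\max J$ and $\sigma y<-0.8\,h$ at that time. Let $s_1$ be the last time before $s_2$ at which $x=\max J$. At $s_1$ we have $\sigma y>0.8\,h$. Between $s_1$ and $s_2$ the curve thus contains an arc that crosses the region $|y|\le0.8\,h(x)$ from one side to the other. Since $h\ge a$, this arc has length at least $1.6\,a$. Its contribution to $\Delta$ is at least $\frac{15}{16}\cdot1.6\,a=1.5\,a$, contrary to \eqref{eq:defect}.

{\sc Step II.} The inequalities $-\frac12\le\psi\le1$ imply $1-\dot x\le4(1-\psi\dot x)$, as one checks separately for the two signs of $\dot x$. Hence
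$$r-x(\ell)=(r-\ell)+\int_0^\ell(1-\dot x)\,ds\le(r-\ell)+4\Delta<6a<Ta .$$

{\sc Step III.} By Lemma~\ref{lem:label}(c),
$$\int_0^\ell\frac{q^2}{1+q^2}\,ds\le\int_0^\ell\big(1-e^{-q^2}\big)\,ds\le2\Delta<3a .$$
So the curve spends time less than $6a$ in the set $|q|\ge1$. Lemma~\ref{lem:Lip} gives $(1+|q|)^{1/4}\le2^{1/4}+6<8$ along $\gamma$, and therefore $1+q^2\le2^{24}$. It follows that
$$|W|\le\int_0^\ell q^2\,ds+o(a)\le3\cdot2^{24}a+o(a)<Ta .$$
This is the desired contradiction.
\end{proof}

\section{Homology of small balls}

\subsection{Horizontal loops}

We now join two branches and correct the remaining displacement in the fiber.

\begin{proposition}\label{prop:loop}
For each $\kappa\in\calK$ there is a loop $\Gamma_\kappa$ in the open ball $B(0,r)$ such that, for $\kappa'\in\calK$, the winding number of $\Theta_{\kappa'}\circ\Gamma_\kappa$ about zero is $\pm1$ if $\kappa'=\kappa$, and $0$ otherwise.
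\end{proposition}

\begin{proof}
{\sc Step I. Following the rails.} Write $\kappa=\sum2^i\varepsilon_i$, and note that $r_\kappa>2\rho$. Define a continuous function $\eta$ on $[0,r_\kappa]$ by
$$\eta(x)=\begin{cases}0&\text{if }x\le\frac{15}{16}\rho,\\(b^2+2bc\,\varepsilon_i)^{1/2}&\text{if }|t_i|\le3,\ i<N,\\h(x)&\text{if }t_N\ge-3,\end{cases}$$
and by affine interpolation on the remaining intervals. Then $0\le\eta\le2b$ and
$$\int_0^{r_\kappa}(\eta')^2\,dx=O\Big(\frac{b^2}\rho+\frac{Nc^2}\delta+\frac{b^2}{\rho^3}\Big)=o(a).$$
For $\sigma=\pm1$, let $\gamma_\sigma$ be the graph of $\sigma\eta$, followed by the segment from $(r_\kappa,\sigma a)$ to $(r_\kappa,0)$. Its length is $r_\kappa+a+o(a)$.

On the graph $q=0$, and on the last segment $dx=0$. Hence $W=o(a)$ along the whole lift. Every initial arc of $\gamma_\sigma$ that ends in the half-plane $x\ge r-Ta$ is therefore almost straight, with sign $\sigma$ and label $\kappa$. Since $\psi=1$ on the graph, Lemma~\ref{lem:label}(b) gives
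\begin{equation}\label{eq:branch}
\sigma(Z-\kappa)=r_\kappa-x+o(a)\qquad\text{for }x\ge r-Ta .
\end{equation}
In particular, both lifts end with $(x,y)=(r_\kappa,0)$ and $(Z,W)=(\kappa,0)+o(a)$.

{\sc Step II. Matching $z$ and $w$.} Put $\theta=1/100$. For $|\tau|\le1$, let $R_\pm(\tau)$ be the rectangular loop with successive vertices
$$(r_\kappa,0),\quad(r_\kappa,\pm\theta a),\quad(r_\kappa+\tau a,\pm\theta a),\quad(r_\kappa+\tau a,0).$$
On these loops $q=\frac12(y^2/a^2-1)$ and $f=-S(y/a)\Psi(q)$. Traversing $R_+(\tau_1)$ and then $R_-(\tau_2)$ changes $(Z,W)/a$ by
$$\big(A_1(\tau_1-\tau_2),\ A_2(\tau_1+\tau_2)\big)+o(1),$$
where
$$A_1=-S(\theta)\,\Psi\big(\tfrac12(\theta^2-1)\big)\ne0,\qquad A_2=\tfrac14\big((\theta^2-1)^2-1\big)\ne0 .$$
The error term is continuous and uniformly small on $[-1,1]^2$, and the linear part is invertible and independent of $j$. By Brouwer's fixed point theorem, any prescribed change of size $o(1)$ is obtained with some $\tau_1,\tau_2=o(1)$. We append such loops to $\gamma_+$ so that the lifts of $\gamma_+$ and $\gamma_-$ have the same final $x,y,z,w$. This adds $4\theta a+o(a)$ to the length.

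{\sc Step III. Matching the other coordinates.} This step is not needed if $\calI=\emptyset$. The final values of $v_{\alpha\beta}$ on the two lifts differ by numbers $e_{\alpha\beta}=O(\rho^{\alpha+1}b^\beta)$. Put $e_{\alpha\beta}=0$ for the two pairs in $\calI^+\setminus\calI$. Consider the map
$$\Pi(\phi)=\Big(\int t^\alpha\phi(t)^\beta\,dt\Big)_{(\alpha,\beta)\in\calI^+},\qquad\phi\in C_c^\infty\big((\tfrac78,\tfrac{15}{16})\big).$$
Choose $\phi_0$ equal to $e^t$ on a subinterval. The functions $t^\alpha\phi_0^{\beta-1}$ are linearly independent, so $d\Pi(\phi_0)$ is surjective. Restricting $\Pi$ to a finite-dimensional affine subspace, we find a $C^1$-bounded family of functions whose image contains a neighborhood of $\Pi(\phi_0)$. This family does not depend on $j$.

Both curves run along the $x$-axis over $[\frac78\rho,\frac{15}{16}\rho]$. Over this interval the series in \eqref{eq:FG} vanish, so $F=y^m$ and $G=xy^{m-1}$. Let $\lambda=b/\rho$. Replacing the segment by the graph $y=\lambda\phi(x/\rho)$ changes the vertical coordinate with index $(\alpha,\beta)\in\calI^+$ by $\rho^{\alpha+1}\lambda^\beta\,\Pi_{\alpha\beta}(\phi)$. Since
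$$\frac{e_{\alpha\beta}}{\rho^{\alpha+1}\lambda^\beta}=O(\rho),$$
we can use $\phi_0$ in $\gamma_-$ and a suitable member of the family in $\gamma_+$ to make the two endpoints in $M_\calI$ coincide. The lengths increase by $O(\lambda^2/\rho)=o(a)$. The new arcs lie in $R$, in the region where $f=q=0$. Hence $Z$ and $W$ change only by $o(a)$.

{\sc Step IV. Winding numbers.} Both curves now have length at most $r_\kappa+1.05\,a<r$. Their lifts therefore form a loop $\Gamma_\kappa$ in $B(0,r)$, along which $W=o(a)$.

Each curve meets the line $x=r-Ta$ exactly once. The second component of $\Theta_{\kappa'}$ is positive before this moment and negative after it. By \eqref{eq:branch} and \eqref{eq:K}, the first component at this moment equals
$$\kappa-\kappa'+\sigma\,\omega_\sigma,\qquad\text{where }(T-2)a<\omega_\sigma<Ta .$$
So $\Theta_{\kappa'}\circ\Gamma_\kappa$ meets the horizontal axis of $\real^2$ exactly twice. The two points lie on opposite sides of zero if $\kappa'=\kappa$, and on the same side otherwise.
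\end{proof}

\subsection{The main result}

\begin{theorem}\label{th:main}
Let $M_\calI=\real^n$, $n=4+|\calI|$, carry the smooth bracket generating structure of rank two defined in Section~\ref{sec:sum}. There is $r_0>0$ such that the following statements hold for every $0<r<r_0$.
\begin{itemize}
\item[(a)] The groups $H_1(B(0,r);\integer)$ and $H_1(\overline B(0,r);\integer)$ have rank at least $2^{1/r}$. In particular, neither ball is simply connected.
\item[(b)] The sphere $\Sigma(0,r)$ is not homeomorphic to the Euclidean sphere $\mathbb S^{n-1}$.
\end{itemize}
\end{theorem}

\begin{proof}
{\bf (a)} Choose $j$ with $3\rho_j\le r\le12\rho_j$. By Proposition~\ref{prop:gap}, the winding numbers of the maps $\Theta_\kappa$ define a homomorphism from the first homology group of either ball to $\integer^{\calK}$. It is surjective by Proposition~\ref{prop:loop}. Now apply \eqref{eq:count}.

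{\bf (b)} The complement of a topologically embedded $\mathbb S^{n-1}$ in $\mathbb S^n=\real^n\cup\{\infty\}$ has trivial first homology \cite[Proposition~2B.1]{Hatcher}. The ball $B(0,r)$ is open and closed in the complement of $\Sigma(0,r)$, and its first homology is nontrivial by (a).
\end{proof}

\begin{corollary}
Let $2\le k<n$. The assertion that, for every smooth sub-Riemannian structure of rank $k$ in dimension $n$, the sufficiently small balls about each point are standard, is true if and only if $k=n-1$.
\end{corollary}

\begin{proof}
The case $k=n-1$ is Theorem~\ref{th:corankone}. If $k\le n-2$, choose $\calI$ with $n-k-2$ elements, and take the product of $M_\calI$ with the Euclidean space $\real^{k-2}$. Its ball of radius $r$ about the origin retracts onto the corresponding ball of $M_\calI$, so Theorem~\ref{th:main}(a) applies.
\end{proof}

\subsection{An equiregular example}

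\begin{corollary}
There is a smooth equiregular structure of rank two that satisfies the conclusions of Theorem~\ref{th:main}, and whose nilpotent approximations at all points are isometrically isomorphic to one Carnot group.
\end{corollary}

\begin{proof}
Choose $\calI$ so that $\calI^+=\{(\alpha,\beta)\colon\alpha\ge0,\ \beta\ge1,\ \alpha+\beta\le m\}$. The series in \eqref{eq:FG} have degree less than $m-1$ in $y$, and so
$$V_{0m}=m!\,\partial_z,\qquad V_{1,m-1}=(m-1)!\,\partial_w .$$
The $v$-components of the fields $V_{\alpha\beta}$, $(\alpha,\beta)\in\calI$, form a triangular matrix with nonzero constant diagonal. Hence $X$, $Y$ and the fields $V_{\alpha\beta}$, $(\alpha,\beta)\in\calI^+$, form a frame at every point. By \eqref{eq:brackets}, the brackets of length at most $l$ span the same space as $X$, $Y$ and the fields $V_{\alpha\beta}$ with $\alpha+\beta<l$. Thus the structure is equiregular.

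At every point, the associated graded Lie algebra has orthonormal generators $X,Y$. Its structure is given by \eqref{eq:brackets}, with commuting $V_{\alpha\beta}$ and with $V_{\alpha\beta}=0$ for $\alpha+\beta>m$. This is the free metabelian nilpotent Lie algebra of rank two and step $m+1$.
\end{proof}

\begin{remark}
If the two series in \eqref{eq:FG} are omitted, the structure admits dilations, and its balls about the origin are standard. The series vanish to infinite order at the origin and tend to zero in the $C^\infty$ topology as $j_0\to\infty$. Thus the topology of small balls is not determined by the Taylor series of the structure at the center, and it is not stable under smooth perturbations.
\end{remark}

\begin{remark}
The construction uses flat functions, so it does not decide the question for real-analytic structures of corank at least two. It also does not decide whether small spheres must be connected.
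\end{remark}

\end{document}
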